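# An exact stability criterion for a constant magnetic field in 2D MHD with only magnetic diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the inviscid, resistive, incompressible MHD equations on $\mathbb T^2$ near a constant magnetic field $n\neq0$. For every real $N>2$ we prove that this equilibrium is nonlinearly stable in $H^N$ if and only if $\sum_{k\ne0}|k|^{4-2N}|n\cdot k|^{-2}<\infty$. If $n$ is Diophantine with exponent $r$, this gives stability for $N>r+2$, where earlier results required $N>\min(3r+3,\,2r+5)$. For almost every $n$, stability holds exactly when $N>3$. If $n$ is not Diophantine, stability fails for every $N>2$.

## 1. Introduction

Let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ and $n\in\mathbb R^2\setminus\{0\}$. A perturbation $U=(u,b)$ of the equilibrium $(0,n)$ solves
$$
\partial_tu+u\cdot\nabla u+\nabla p=B\cdot\nabla b,\qquad
\partial_tb-\Delta b+u\cdot\nabla b=B\cdot\nabla u,\qquad B=n+b. \tag{1}
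$$
Throughout, $u$ and $b$ are divergence free and have mean zero. The vector $n$ is *Diophantine with exponent $r$* if, for some $c>0$,
$$
|n\cdot k|\ge c|k|^{-r}\qquad\text{for all }k\in\mathbb Z^2\setminus\{0\}. \tag{2}
$$

### Known results

Assume (2) with $r>1$. After the three-dimensional work of Chen, Zhang and Zhou [2], global stability of (1) in $H^N(\mathbb T^2)$ was proved in the following ranges.

| Reference | Regularity required |
|---|---|
| Zhai [12] | $N\ge(2\beta+3)r+\alpha+2\beta+5$, with $\alpha,\beta>0$ |
| Xie, Jiu and Liu [10] | $N>3r+3$ |
| Bie, Fang and Zhou [1] | $N>2r+5$, with $N$ an integer |

The last two are the best results I know of, and both need $N>6$. They give the decay rate $(1+t)^{-(N-\gamma)/(2r+2)}$ in $H^\gamma$, for $r+1\le\gamma\le N$ in [10] and for $0\le\gamma\le N$ in [1].

For $n$ along a coordinate axis, global results are known under symmetry assumptions on the data [13, 5]. For $n=0$, small data give global solutions, with bounds that grow in time [9, 11].

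These papers leave two questions open. Xie, Jiu and Liu [10] ask for the lowest admissible regularity. Zhai [12] and Bie, Fang and Zhou [1] ask whether the Diophantine condition can be removed. We answer both questions for the stability problem.

### New results

Put
$$
\Sigma_N(n)=\sum_{k\in\mathbb Z^2\setminus\{0\}}\frac{1}{|k|^{2N-4}\,|n\cdot k|^2}\in(0,\infty].
$$

**Theorem 1.** *Let $n\ne0$ and let $N>2$ be real.*

**(a) Stability.** *Suppose $\Sigma_N(n)<\infty$. There are $\varepsilon_0,C>0$ such that every datum with $\|U_0\|_{H^N}\le\varepsilon_0$ gives a unique solution $U\in C([0,\infty);H^N)$ of (1), and*
$$
\sup_{t\ge0}\|U(t)\|_{H^N}^2+\int_0^\infty\big(\|\nabla b\|_{H^N}^2+\|n\cdot\nabla u\|_{H^{N-1}}^2\big)\,dt\le C\|U_0\|_{H^N}^2 . \tag{3}
$$
*Moreover $\|U(t)\|_{H^N}\to0$ as $t\to\infty$. For every $r$ for which (2) holds (this includes $r=N-2$),*
$$
\|U(t)\|_{H^\gamma}\le C_r(1+t)^{-\frac{N-\gamma}{2r+2}}\|U_0\|_{H^N},\qquad 0\le\gamma\le N. \tag{4}
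$$

**(b) Instability.** *Suppose $\Sigma_N(n)=\infty$. For every $\varepsilon>0$ there are $T>0$ and a smooth solution of (1) on $[0,T]$ with*
$$
\|U(0)\|_{H^N}\le\varepsilon,\qquad\|u(T)\|_{H^N}\ge1/\varepsilon .
$$

Let $r(n)\in[1,\infty]$ be the infimum of the exponents for which (2) holds.

**Corollary 2.**

1. *The equilibrium is stable in $H^N$ for $N>r(n)+2$ and unstable for $2<N<r(n)+2$.*
2. *For almost every $n$, and for every $n$ with irrational algebraic slope, it is stable for $N>3$ and unstable for $2<N\le3$.*
3. *If the direction of $n$ is rational or its slope is a Liouville number, it is unstable for every $N>2$.*

So the Diophantine condition cannot be removed from the stability theorems of [12, 10, 1]. Part (a) contains the theorem of [12], whose decay exponent is at most that in (4). Part (b) concerns growth of norms. It does not decide whether solutions are global in the unstable case.

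### Method and credit

The Fourier mode $k$ is damped at a rate comparable to $(n\cdot k)^2/|k|^2$. We capture this damping with the cross term of [2, 12], in the form used in [10].

The earlier proofs bound $\int\|\nabla u\|_{L^\infty}dt$. We show that only derivatives of $u$ along $n$ need to be integrable in time, and that square integrability is enough for the others. An anisotropic estimate of this kind appears in Elgindi's work on the porous medium equation [3]. As in [1], we estimate the time integral by Duhamel's formula in Fourier variables. To avoid a loss of derivatives, we start that formula for each mode at its own damping time. Small divisors are summed by Rüssmann's separation argument [8].

The instability proof uses short-wave geometric optics, in the tradition of Friedlander–Vishik [4] and Lifschitz–Hameiri [6]. A slowly decaying shear flow stretches a wave packet faster than the magnetic field damps it. If the terms of $\Sigma_N(n)$ are unbounded, one shear flow is enough. Otherwise we arrange for many shear flows to act one after another.

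## 2. Notation and small divisors

We use positively oriented orthonormal coordinates in which $n=(|n|,0)$. The frequencies $k$ then range over a rotated copy of $\mathbb Z^2$, and $k_1=n\cdot k/|n|$. Sums are over nonzero frequencies. Set
$$
s=N-1,\qquad\theta_k=\frac{|k_1|}{|k|},\qquad w_k=\frac1{\theta_k|k|^{s}},\qquad\text{so that}\quad\sum_kw_k^2=|n|^2\,\Sigma_N(n).
$$
Let $\Theta$ be the Fourier multiplier with symbol $\theta_k$. We often use
$$
|p\times q|\le|p||q|(\theta_p+\theta_q). \tag{5}
$$

The measure on $\mathbb T^2$ is normalized. For $f$ with Fourier coefficients $f_k$, put
$$
\|f\|_m^2=\sum|k|^{2m}|f_k|^2,\qquad\|f\|_A=\sum|f_k|,
$$
and let $\langle\cdot,\cdot\rangle_m$ be the inner product of $\|\cdot\|_m$. For mean-zero $f$ and $\eta>0$ we have $\|f\|_{L^\infty}\le\|f\|_A\lesssim\|f\|_{1+\eta}$. Constants may depend on $n$ and on the Sobolev indices.

Write $u=\nabla^\perp\psi$, $b=\nabla^\perp\phi$, $\omega=\Delta\psi$ and $j=\Delta\phi$, where $\nabla^\perp=(-\partial_2,\partial_1)$. Then (1) becomes
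$$
\partial_t\omega+u\cdot\nabla\omega=B\cdot\nabla j,\qquad\partial_t\phi-\Delta\phi=B\cdot\nabla\psi. \tag{6}
$$

We use the standard local theory given by the energy method. For $m>2$, data in $H^m$ give a unique local solution that is continuous in $H^m$, and it continues as long as its $H^m$ norm stays bounded.

By Dirichlet's approximation theorem, infinitely many $k$ satisfy $|k_1|\lesssim|k|^{-1}$. For these $k$,
$$
w_k\gtrsim|k|^{2-s}. \tag{7}
$$
Hence $\sup w_k<\infty$ forces $s\ge2$, and $\sum w_k^2<\infty$ forces $s>2$.

**Lemma 3.** *If $\sup w_k<\infty$, then for all $K\ge1$ and $x>0$,*
$$
\sum_{K/2<|k|\le K}\min(w_k,x)^2\lesssim\min(x,1).
$$

*Proof.* The hypothesis says that $|k_1|\gtrsim|k|^{1-s}$. Apply this to differences of frequencies. It shows that the numbers $k_1$ with $|k|\le K$, including $0$, are $cK^{1-s}$-separated. Since $w_k=|k|^{1-s}/|k_1|$, the $i$-th largest $w_k$ in the shell is $O(1/i)$. Finally, $\sum_i\min(1/i,x)^2\lesssim\min(x,1)$. ∎

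*Proof of Corollary 2 from Theorem 1.* If (2) holds, Lemma 3 applies with $N=r+2$. So the dyadic blocks of $\Sigma_{r+2}(n)$ are bounded, and $\Sigma_N(n)<\infty$ for every $N>r+2$. Conversely, $\Sigma_N(n)<\infty$ implies (2) with $r=N-2$. This proves assertion 1, and also assertion 3, where $r(n)=\infty$.

We have $r(n)=1$ for almost every $n$ by the Borel–Cantelli lemma, and for irrational algebraic slopes by Roth's theorem [7]. Also $\Sigma_3(n)=\infty$ by (7). This proves assertion 2. ∎

The next lemma is needed only in Section 6.

**Lemma 4.** *Suppose $\sup w_k<\infty$ and $\sum w_k^2=\infty$. For all $\eta>0$ and $d>1$ there are frequencies $k^{(1)},k^{(2)},\dots$ tending to infinity with*
$$
w_{k^{(i)}}\ge|k^{(i)}|^{-\eta},\qquad|k^{(i+1)}|\ge|k^{(i)}|^d,\qquad\sum_iw_{k^{(i)}}^2=\infty .
$$

*Proof.* If $s=2$, take a sparse sequence satisfying (7).

If $s>2$, we may assume $\eta<s-2$. Let $\mathcal K=\{k:w_k\ge|k|^{-\eta}\}$. By Lemma 3, $\sum_{k\notin\mathcal K}w_k^2<\infty$. Since $w_{lk}=l^{-s}w_k$ for integers $l\ge1$, each element of $\mathcal K$ is a multiple of a primitive element of $\mathcal K$, and the sum of $w_k^2$ over these primitive elements diverges.

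If $k,k'\in\mathcal K$ are not parallel and $|k|\le|k'|$, then (5) gives
$$
1\le|k\times k'|\le2|k'|\,|k|^{1+\eta-s}.
$$
Thus $|k'|\ge\frac12|k|^{s-1-\eta}$, and $s-1-\eta>1$. List the primitive elements of $\mathcal K$, up to sign, by increasing length. Split the list according to the index modulo a large integer. One class has a divergent sum, and after deleting finitely many terms it has the required growth. ∎

## 3. Anisotropic energy estimates

For $U=(u,b)$ define
$$
D_m(U)=\|\Theta u\|_m^2+\|b\|_{m+1}^2,\qquad g(U)=\|\Theta\omega\|_A+\|\nabla U\|_A^2,
$$
$$
E_m(U)=\|U\|_m^2-c_*\langle b,(-\Delta)^{-1}n\cdot\nabla u\rangle_m .
$$
Here $c_*=c_*(n)>0$ is small, so $E_m(U)$ is comparable to $\|U\|_m^2$.

Suppose $\partial_tu=n\cdot\nabla b+F$ and $\partial_tb=\Delta b+n\cdot\nabla u+G$. The time derivative of the inner product in $E_m$ is
$$
|n|^2\|\Theta u\|_m^2-\langle b,n\cdot\nabla u\rangle_m-|n|^2\|\Theta b\|_m^2+\langle G,(-\Delta)^{-1}n\cdot\nabla u\rangle_m+\langle b,(-\Delta)^{-1}n\cdot\nabla F\rangle_m .
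$$
Since $\|n\cdot\nabla u\|_{m-1}=|n|\,\|\Theta u\|_m$, Young's inequality gives, for small $c_*$,
$$
E_m'+cD_m\le2\langle F,u\rangle_m+C\big(\|F\|_{m-1}^2+\|G\|_{m-1}^2\big). \tag{8}
$$

We say that $\tilde U$ has *residual* $\rho$ if it solves the Leray-projected system (1) with a divergence-free, mean-zero forcing $\rho$.

**Lemma 5.** *Let $U$ be a smooth solution on $[0,T]$ with $\int_0^Tg(U)\,dt\le\Gamma$, and let $m>2$. The constants below depend on $\Gamma$ but not on $T$.*

**(i)** *We have*
$$
\sup_t\|U\|_m^2+\int_0^TD_m(U)\,dt\lesssim\|U(0)\|_m^2 .
$$
*The same holds, uniformly in $L\ge1$, with the weight $|k|^m$ replaced by $|k|^m\min(1,|k|/L)$.*

**(ii)** *If $\tilde U$ is smooth, has residual $\rho$, and satisfies $\int_0^Tg(\tilde U)\,dt\le\Gamma$, then $V=U-\tilde U$ satisfies*
$$
\sup_t\|V\|_0+\Big(\int_0^TD_0(V)\,dt\Big)^{1/2}\lesssim\|V(0)\|_0+\|\rho\|_{L^1_tL^2}+\|\rho\|_{L^2_tL^2}.
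$$

**(iii)** *If $\theta_k\gtrsim|k|^{-\sigma}$ for all $k$, then for $0\le\gamma\le m$,*
$$
\|U(t)\|_\gamma\lesssim(1+t)^{-\frac{m-\gamma}{2\sigma}}\|U(0)\|_m .
$$

*Proof.* (i) Apply (8) with $F,G$ the nonlinear terms of (1). They are in divergence form, so
$$
\|F\|_{m-1}+\|G\|_{m-1}\lesssim\|U\|_A\|U\|_m,\qquad|\langle b\cdot\nabla b,u\rangle_m|\lesssim\|b\|_A\|b\|_{m+1}\|u\|_m .
$$
For the remaining term, put $\Lambda(k)=|k|^{2m-2}$. Then
$$
\langle u\cdot\nabla u,u\rangle_m=\langle u\cdot\nabla\omega,\omega\rangle_{m-1}=\sum_{p+q+k=0}\frac{p\times q}{|p|^2}\,\Lambda(k)\,\omega_p\omega_q\omega_k .
$$
After symmetrization in $(p,q,k)$ the coefficient is
$$
\frac{p\times q}6\left[\frac{\Lambda(k)-\Lambda(q)}{|p|^2}+\frac{\Lambda(p)-\Lambda(k)}{|q|^2}+\frac{\Lambda(q)-\Lambda(p)}{|k|^2}\right].
$$
By symmetry we may assume $|p|\le|q|\le|k|\le2|q|$. By the mean value theorem the bracket is $O(\Lambda(q)/(|p||q|))$. By (5) the coefficient is $O\big((\theta_p+\theta_q)|q|^{m-1}|k|^{m-1}\big)$. Therefore
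$$
|\langle u\cdot\nabla u,u\rangle_m|\lesssim\|\Theta\omega\|_A\|u\|_m^2+\|\omega\|_A\|\Theta u\|_m\|u\|_m .
$$
Young's inequality gives $E_m'+cD_m\le Cg(U)E_m$, and Gronwall's lemma applies.

The argument uses only that $\Lambda$ is radial with $0\le k\cdot\nabla\Lambda\lesssim\Lambda$. This holds uniformly in $L$ for the modified weight.

(ii) Apply (8) with $m=0$ to $V=(v,h)$. The differences of the nonlinear terms are $O\big((\|U\|_A+\|\tilde U\|_A)\|V\|_0\big)$ in $\|\cdot\|_{-1}$. Their contribution to $\langle F,v\rangle_0$ is
$$
\langle b\cdot\nabla h+h\cdot\nabla\tilde b,v\rangle_0-\langle v\cdot\nabla\tilde u,v\rangle_0 .
$$
The first term is $O\big((\|b\|_A+\|\nabla\tilde b\|_A)\|h\|_1\|v\|_0\big)$. Every entry of $\nabla\tilde u$ except $\partial_2\tilde u_1$ is bounded by $\|\Theta\tilde\omega\|_A$. The exceptional entry multiplies $v_1v_2$, and $\|v_2\|_0=\|\Theta v\|_0$. Hence
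$$
E_0(V)'+cD_0(V)\le C\big(g(U)+g(\tilde U)\big)E_0(V)+C\|\rho\|_0E_0(V)^{1/2}+C\|\rho\|_0^2, \tag{9}
$$
which gives (ii).

(iii) Take $\tilde U=0$ in (9). By interpolation,
$$
D_0(U)\gtrsim\|U\|_{-\sigma}^2\ge\|U\|_0^{2+2\sigma/m}\|U\|_m^{-2\sigma/m}.
$$
By (i), the function $y=\exp(-C\int_0^tg)\,E_0(U)/\|U(0)\|_m^2$ satisfies $y'\le-cy^{1+\sigma/m}$. So $y\lesssim(1+t)^{-m/\sigma}$. This is the case $\gamma=0$, and interpolation with (i) gives the rest. ∎

In particular, a smooth solution stays smooth as long as $\int g(U)\,dt$ is finite.

## 4. Proof of Theorem 1(a)

Assume $\sum w_k^2<\infty$. Then $s>2$ and $\theta_k\gtrsim|k|^{-s}$. For a smooth solution on $[0,T]$ put
$$
R=\sup_{[0,T]}\|U\|_N+\Big(\int_0^TD_N(U)\,dt\Big)^{1/2}.
$$

**Proposition 6.** *There are $R_0,C>0$, independent of $T$, such that $R\le R_0$ implies $\int_0^Tg(U)\,dt\le CR$.*

*Proof.* Assume $R\le1$. By Cauchy–Schwarz,
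$$
\|\nabla U\|_A=\sum w_k\,\theta_k|k|^N|U_k|\lesssim D_N(U)^{1/2}. \tag{10}
$$
So it remains to bound $\int\|\Theta\omega\|_A\,dt$. Define
$$
P(t)=(1+t)^{\frac1{2s}},\qquad\pi_k(t)=1+\frac{P(t)}{|k|},\qquad M=\sum_k\Big(\theta_k\|\pi_k\omega_k\|_{L^1(0,T)}+\|\pi_k\omega_k\|_{L^2(0,T)}\Big).
$$
The number $M$ is finite because $U$ is smooth. Since $|u_k|=|\omega_k|/|k|$, Minkowski's inequality gives
$$
\big\|\,\|\Theta\omega\|_A+P\|\Theta u\|_A\big\|_{L^1_t}+\big\|\,\|\omega\|_A+P\|u\|_A\big\|_{L^2_t}\le M. \tag{11}
$$
The second equation in (6) gives
$$
\|b(t)\|_A\lesssim e^{-t}R+\int_0^t(t-\tau)^{-1/2}e^{-(t-\tau)/2}\|u(\tau)\|_A\,d\tau .
$$
Since $P(t)\le P(\tau)P(t-\tau)$, it follows that
$$
\big\|P\|b\|_A\big\|_{L^2_t}\lesssim R+M. \tag{12}
$$
We will show that $M\lesssim R+RM$.

**Step 1: a single mode.** Put $a=n\cdot k$, $f=b\cdot\nabla j-u\cdot\nabla\omega$ and $\zeta=b\cdot\nabla\psi$. By (6),
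$$
\frac d{dt}\begin{pmatrix}\omega_k\\ j_k\end{pmatrix}=\begin{pmatrix}0&ia\\ ia&-|k|^2\end{pmatrix}\begin{pmatrix}\omega_k\\ j_k\end{pmatrix}+\begin{pmatrix}f_k\\-|k|^2\zeta_k\end{pmatrix}.
$$
Let $\mathsf S(t)$ be the propagator of the homogeneous system. Applied to one mode, (8) gives $|\mathsf S(t)|\lesssim e^{-c\theta_k^2t}$, and we may take $c\le\frac12$. The matrix equals its transpose, so
$$
|\mathsf S_{12}(t)|=|\mathsf S_{21}(t)|=\Big|a\int_0^te^{-|k|^2(t-\tau)}\mathsf S_{11}(\tau)\,d\tau\Big|\lesssim\frac{\theta_k}{|k|}e^{-c\theta_k^2t}.
$$
Because $|k|^{-1}\lesssim\theta_k^{1/s}$, for $t\ge\tau$ we have
$$
\pi_k(t)\le\pi_k(\tau)+C\big(\theta_k^2(t-\tau)\big)^{1/(2s)} .
$$
With a smaller $c$, Duhamel's formula therefore gives, for $t\ge t'$,
$$
\begin{aligned}
\pi_k(t)|\omega_k(t)|\lesssim{}&e^{-c\theta_k^2(t-t')}\pi_k(t')\big(|\omega_k(t')|+|j_k(t')|\big)\\
&+\int_{t'}^te^{-c\theta_k^2(t-\tau)}\pi_k(\tau)\big(|f_k|+\theta_k|k||\zeta_k|\big)(\tau)\,d\tau .
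\end{aligned}\tag{13}
$$

**Step 2: the starting time.** Let
$$
\tau_k=\theta_k^{-2},\qquad d_k^2=\theta_k^2\int_0^T\big(|\omega_k|^2+|j_k|^2\big)\,dt .
$$
Then
$$
\sum\theta_k^{-1}d_k=\sum w_k|k|^sd_k\lesssim R .
$$
For $t\le\tau_k$ we have $\pi_k(t)\lesssim1$. By Cauchy–Schwarz, these times contribute $O(\theta_k^{-1}d_k)$ to the $k$-th term of $M$.

If $\tau_k<T$, averaging gives a time $t'\in[\tau_k/2,\tau_k]$ with $|\omega_k(t')|^2+|j_k(t')|^2\le2d_k^2$. We use (13) from that time. Both $\theta_k\|e^{-c\theta_k^2t}\|_{L^1(0,\infty)}$ and $\|e^{-c\theta_k^2t}\|_{L^2(0,\infty)}$ are $O(\theta_k^{-1})$. Summing over $k$ gives
$$
M\lesssim R+\int_0^T\sum_{k:\,\tau_k\le2t}\theta_k^{-1}\pi_k|f_k|\,dt+\int_0^T\sum_k(|k|+P)|\zeta_k|\,dt. \tag{14}
$$

**Step 3: the nonlinear terms.** Since $|p+q|\le2|p||q|$,
$$
\sum_k(|k|+P)|\zeta_k|\lesssim\|j\|_A\big(\|\omega\|_A+P\|u\|_A\big).
$$
By (10) and (11), the last integral in (14) is $O(RM)$.

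If $\tau_k\le2t$, then $w_k\lesssim(P(t)/|k|)^s$. We use $\sum w_k^2<\infty$ for $|k|\le P$ and Lemma 3 for $|k|>P$. As $s>2$,
$$
\sum_{\tau_k\le2t}w_k^2(|k|+P)^2\lesssim P^2+\sum_{K\ge P\text{ dyadic}}K^2(P/K)^s\lesssim P^2 .
$$
Now $\theta_k^{-1}\pi_k=w_k(|k|+P)|k|^{s-1}$, so Cauchy–Schwarz gives
$$
\sum_{\tau_k\le2t}\theta_k^{-1}\pi_k|f_k|\lesssim P\|f\|_{s-1}.
$$
By (5), the symbol $(p\times q)/|p|^2$ of $u\cdot\nabla\omega$ is at most $(\theta_p+\theta_q)\max(|p|,|q|)/\min(|p|,|q|)$ in absolute value. The term $b\cdot\nabla j$ has the same symbol. Placing the lower frequency in $\ell^1$, we obtain
$$
\|f\|_{s-1}\lesssim\|\Theta u\|_A\|\omega\|_s+\|u\|_A\|\Theta\omega\|_s+\|b\|_A\|j\|_s .
$$
By (11) and (12), $\int_0^TP\|f\|_{s-1}\,dt\lesssim R(R+M)$.

Thus (14) gives $M\lesssim R+RM$, and so $M\lesssim R$ for small $R$. With (10) and (11), this proves the proposition. ∎

**End of the proof of Theorem 1(a).** First let $U_0$ be smooth. As long as $\int_0^Tg(U)\,dt\le1$, Lemma 5(i) gives $R\le C\|U_0\|_N$. If $\varepsilon_0$ is small, Proposition 6 then gives $\int_0^Tg(U)\,dt\le\frac12$. By continuity the solution is global, and $\int_0^\infty g(U)\,dt\le\frac12$. Lemma 5(i) gives (3). Lemma 5(iii) with $\sigma=r+1$ gives (4).

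For general $U_0\in H^N$, apply this to the Fourier truncations of $U_0$. By the $L^2$ estimate for differences, the resulting solutions converge in $L^2$ to the local $H^N$ solution on its interval of existence. The bounds pass to the limit by lower semicontinuity, so that solution is global and satisfies (3) and (4).

Finally, the weighted form of Lemma 5(i) gives
$$
\|U(t)\|_N^2\le L^{2N}\|U(t)\|_0^2+C\sum_k|k|^{2N}\min(1,|k|/L)^2\,|(U_0)_k|^2 .
$$
Letting $t\to\infty$ and then $L\to\infty$ shows that $\|U(t)\|_N\to0$. ∎

## 5. Wave packets and instability

Given a smooth solution on $[0,T]$, let $\Phi_{t,t'}$ be the flow map of $u$ from time $t'$ to time $t$. A *ray* is a solution $(X,\xi)$, with $\xi\neq0$, of
$$
\dot X=u(t,X),\qquad\dot\xi_i=-\sum_l\partial_iu_l(t,X)\,\xi_l .
$$
Thus $\xi(t)=D\Phi_{T,t}(X(t))^{\mathsf T}\xi(T)$. The *damping* and the *gain* of a ray on $[0,T]$ are
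$$
Q=\int_0^T\frac{(B(t,X)\cdot\xi)^2}{|\xi|^2}\,dt,\qquad\mathcal G=s\log\frac{|\xi(T)|}{|\xi(0)|}-Q .
$$

### 5.1 Construction of wave packets

Fix a smooth solution $\bar U$ on $[0,T]$, a frequency $k$, a point $x_*$ and a smooth real function $\chi$. Put
$$
\lambda=|k|,\qquad S(t,x)=\lambda^{-1}k\cdot\big(\bar\Phi_{T,t}(x)-x_*\big),\qquad\xi=\nabla S,\qquad\mathsf D=\partial_t+\bar u\cdot\nabla,
$$
with the flow lifted to $\mathbb R^2$. Then $e^{i\lambda S}$ is periodic and $\mathsf DS=0$. Along each trajectory, $\xi$ is the ray with $\xi(T)=k/\lambda$.

The linearization of (6) at $\bar U$ is given by
$$
\mathcal L_1=\mathsf D\Delta\psi-\bar B\cdot\nabla\Delta\phi+\nabla^\perp\psi\cdot\nabla\bar\omega-\nabla^\perp\phi\cdot\nabla\bar j,\qquad
\mathcal L_2=\mathsf D\phi-\Delta\phi-\bar B\cdot\nabla\psi .
$$
Insert
$$
(\psi,\phi)=e^{i\lambda S}\sum_{l=0}^2\lambda^{-l}\,(p_l,\ \lambda^{-1}q_l).
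$$
Up to terms involving only amplitudes of index less than $l$:

- the coefficient of $\lambda^{2-l}e^{i\lambda S}$ in $\mathcal L_1$ is $-\mathsf D(|\xi|^2p_l)+i(\bar B\cdot\xi)|\xi|^2q_l$;
- the coefficient of $\lambda^{1-l}e^{i\lambda S}$ in $\mathcal L_2$ is $|\xi|^2q_l-i(\bar B\cdot\xi)p_l$.

We cancel these coefficients for $l=0,1,2$ by solving in turn
$$
\Big(\mathsf D+\frac{(\bar B\cdot\xi)^2}{|\xi|^2}\Big)\big(|\xi|^2p_l\big)=r_l,\qquad q_l=\frac{i\,\bar B\cdot\xi}{|\xi|^2}\,p_l+r_l', \tag{15}
$$
with $p_0(T)=\chi$ and $p_1(T)=p_2(T)=0$. Here $r_0=r_0'=0$. For $l\ge1$, the terms $r_l,r_l'$ are linear differential expressions in the earlier amplitudes. Their coefficients are polynomials in $|\xi|^{-2}$, $\xi$, $\bar U$ and their derivatives.

Define
$$
W=(u_W,b_W)=\lambda^{-N-1}\operatorname{Re}\,(\nabla^\perp\psi,\nabla^\perp\phi).
$$
Fix $m\ge 2N$. Below, $H$ denotes a polynomial in the sup norms of finitely many space-time derivatives of $\bar U,\xi,p_l,q_l$. Its degree and the number of derivatives depend only on $m$ and $N$. Differentiation and interpolation give
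$$
\|u_W\|_\gamma+\|b_W\|_{\gamma+1}\le H\lambda^{\gamma-N}\qquad(0\le\gamma\le m). \tag{16}
$$
By construction, $\mathcal L_1$ and $\nabla\mathcal L_2$ are $O(H\lambda^{-1})$. The terms of (1) quadratic in $W$ are $O(H\lambda^{1-2N})$. So the residual $\rho$ of $\bar U+W$ satisfies
$$
\|\rho\|_0\le H\big(\lambda^{-N-2}+\lambda^{1-2N}\big). \tag{17}
$$
The terminal conditions and (15) give
$$
u_W(T)=\lambda^{-N-1}\nabla^\perp\big(\chi\cos k\cdot(x-x_*)\big),\qquad p_0(0,X(0))=|\xi(0)|^{-2}e^{Q}\,\chi(X(T)), \tag{18}
$$
where the second identity holds along each ray.

Finally, let $\Xi$ be the maximum of $|\xi(0,\cdot)|$ on the support of $p_0(0)$. Then
$$
\|W(0)\|_N\le\Xi^{N+1}\|p_0(0)\|_{L^2}+H\lambda^{-1/2}. \tag{19}
$$
To see this, let $N'$ be the least even integer with $N'\ge N+1$. At $t=0$,
$$
\|e^{i\lambda S}p_0\|_{N'}\le(\lambda\Xi)^{N'}\|p_0\|_{L^2}+H\lambda^{N'-1}.
$$
Interpolate with the $L^2$ norm, noting that $(N+1)/N'\ge\frac12$. All other terms of $W(0)$ contribute $O(H\lambda^{-1})$.

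**Lemma 7.** *Let $N>2$, and let $\bar U$ be a smooth solution on $[0,T]$ with a ray of gain $\mathcal G$. For every $\varepsilon>0$ there is a smooth solution $U$ on $[0,T]$ with*
$$
\|U(0)-\bar U(0)\|_N\le\varepsilon,\qquad\|u(T)\|_N\ge c\,\varepsilon e^{\mathcal G},
$$
*where $c>0$ depends only on $N$.*

*Proof.* Changing $\mathcal G$ by at most $1$, we may assume that $\xi(T)$ is a unit vector in a lattice direction. Let $k\to\infty$ in that direction, with $x_*=X(T)$. Then $S$, the amplitudes and $H$ do not depend on $\lambda$.

Choose $\chi$ supported so close to $x_*$ that $|\xi(0)|$ and $e^Q$ vary by at most a factor $2$ among the rays ending in its support. By (18) and (19),
$$
\limsup_{\lambda\to\infty}\|W(0)\|_N\le C_Ne^{-\mathcal G}\|\chi\|_{L^2}.
$$
Normalize $\chi$ so that the right side equals $\varepsilon/2$.

Let $U$ be the solution with datum $\bar U(0)+W(0)$, and put $V=U-\bar U-W$. As long as $\|V\|_N\le1$, both $g(U)$ and $g(\bar U+W)$ are bounded independently of $\lambda$, because $N>2$. Lemma 5(ii) and (17) then give $\|V\|_0=O(\lambda^{-N-1})$. Lemma 5(i) and (16) give $\|V\|_{2N}=O(\lambda^N)$. So $\|V\|_N=O(\lambda^{-1/2})$. By continuity, for large $\lambda$ the solution $U$ is smooth on $[0,T]$ and this bound holds there.

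By (18), $u_W(T)$ tends weakly to $0$ in $H^N$, and its norm tends to $\|\chi\|_{L^2}/\sqrt2$. Hence $\liminf\|u(T)\|_N\ge\|\chi\|_{L^2}/\sqrt2$. ∎

By Lemma 7, Theorem 1(b) follows from this statement:

> **(★)** For every $\varepsilon\in(0,1)$, smooth solutions with $\|U(0)\|_N\le\varepsilon$ have rays of arbitrarily large gain.

### 5.2 Plane waves

Let $\lambda=|k|$ and $a=n\cdot k$, and assume $2|n|\theta_k\le1$. Let $\nu$ be the smaller root of $\nu(\lambda^2-\nu)=a^2$. Then $|n|^2\theta_k^2\le\nu\le2|n|^2\theta_k^2$. For $\delta\in\mathbb R$, the functions
$$
\psi=\delta\lambda^{-N-1}e^{-\nu t}\cos(k\cdot x),\qquad\phi=-\delta\lambda^{-N-1}\frac a{\lambda^2-\nu}\,e^{-\nu t}\sin(k\cdot x) \tag{20}
$$
solve (6) exactly, because all nonlinear terms vanish. This solution has $\|U(0)\|_N\le|\delta|$.

**Proof of (★) when $\sup w_k=\infty$.** This case includes rational directions, for which some $\theta_k$ vanishes.

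Let $L\ge\max(1,2|n|)$ and choose $k$ with $w_k\ge L/\varepsilon$. Take (20) with $\delta=\varepsilon$, and put
$$
\sigma=\varepsilon\lambda^{-s},\qquad\hat k=k/\lambda,\qquad T=L\sigma^{-2}.
$$
Then $\theta_k\le\sigma/L$, so $\theta_k^2T\le1$ and $\nu T\lesssim1$.

The origin is a stagnation point. The ray equation there is $\dot\xi=\sigma e^{-\nu t}(\hat k^\perp\cdot\xi)\,\hat k$, and it has the solution
$$
\xi(t)=\Big(1+\sigma^2\int_0^te^{-\nu\tau}d\tau\Big)\hat k+\sigma\hat k^\perp .
$$
On $[0,T]$, $|\xi(t)|$ is comparable to $1+\sigma^2t$. Since $b$ is parallel to $\hat k^\perp$ and $|b|\le1$,
$$
\frac{|B\cdot\xi|}{|\xi|}\lesssim\theta_k+\frac\sigma{1+\sigma^2t}.
$$
Hence $Q\lesssim1$ and $\mathcal G\ge s\log L-C$. As $L$ is arbitrary, (★) follows. ∎

## 6. The borderline case

It remains to prove (★) when
$$
\sup w_k<\infty\qquad\text{and}\qquad\sum w_k^2=\infty .
$$
In this case $N\ge3$ and $\theta_k\gtrsim|k|^{-s}$. We will show that a plane wave of size $\delta$ adds a multiple of $\delta w_k$ to the gain, but only $O(\delta^2)$ to the squared norm of the datum.

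For fields defined for $t\ge0$ we use the norms
$$
\mathcal A(U)=\int_0^\infty\big(\|\Theta\omega\|_A+\|\nabla j\|_A\big)\,dt,\qquad\mathcal B(U)^2=\int_0^\infty\|\nabla U\|_A^2\,dt+\sup_{t\ge0}\,(1+t)\|\nabla U\|_A^2 .
$$
Note that $\int_0^\infty g(U)\,dt\le\mathcal A(U)+\mathcal B(U)^2$. For a global smooth solution with $\mathcal A(U)<\infty$, put
$$
\mathcal I(U)=\sup_X\int_0^\infty\partial_2j(t,X(t))\,dt,
$$
where the supremum is over the trajectories of $u$.

### 6.1 Control of rays

**Lemma 8.** *For every $\Gamma\ge1$ there is $\mu_\Gamma\in(0,1)$ with the following property. Let $U$ be a global smooth solution with $\mathcal A(U)\le\Gamma$ and $\mathcal B(U)\le\mu_\Gamma$, and let $T>0$.*

**(i)** *For $t,t'\in[0,T]$ we have $|D\Phi_{t,t'}|\le C_\Gamma(1+T)^{1/2}$.*

**(ii)** *Every ray with $|\xi(T)|=1$ and $|\xi_1(T)|\le\mu_\Gamma(1+T)^{-1/2}$ satisfies*
$$
Q\le1,\qquad\Big|\log|\xi(0)|+\frac1{|n|}\int_0^T\partial_2j(t,X(t))\,dt\Big|\le1 .
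$$

*Proof.* Write $\mu=\mu_\Gamma$. Implicit constants depend on $\Gamma$ but not on $\mu$ or $T$. For small $\mu$ we have $B_1\ge|n|/2$.

Along a trajectory, $\dot B=B\cdot\nabla u+\nabla^\perp j$ and $\dot\omega=B\cdot\nabla j$. Put
$$
y=B\cdot\xi,\qquad z=\frac{\xi_2}{B_1},\qquad\alpha=\frac{\partial_2j}{B_1},\qquad\beta=\frac{\partial_2u_1}{B_1^2}.
$$
Then $\xi=(y/B_1-B_2z,\ B_1z)$. The ray equation gives
$$
\dot y=\nabla^\perp j\cdot\xi=-\alpha y+\dot\omega z,\qquad
\dot\xi_2=-\partial_2u_1\,\xi_1+\partial_1u_1\,\xi_2=-B_1\beta y+(\dot B_1+\partial_2j)z .
$$
The second identity says that $\dot z=\alpha z-\beta y$. With $Y=y-\omega z$ and $\alpha_*=\alpha-\omega\beta$ we obtain
$$
\dot Y=-\alpha_*Y-\omega(\alpha+\alpha_*)z,\qquad\dot z=\alpha_*z-\beta Y .
$$
By hypothesis,
$$
\|\alpha\|_{L^1_t}+\|\alpha_*\|_{L^1_t}\lesssim1,\qquad\|\beta\|_{L^2_t}+\|\omega\|_{L^2_t}\lesssim\mu,\qquad|\omega|+|b|\lesssim\mu(1+t)^{-1/2}.
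$$
Set $I(t)=\int_t^T\alpha_*\,d\tau$, $\tilde Y=e^{-I}Y$ and $\tilde z=e^Iz$. Then $|I|\lesssim1$ and
$$
\tilde Y'=-\omega(\alpha+\alpha_*)e^{-2I}\tilde z,\qquad\tilde z'=-\beta e^{2I}\tilde Y .
$$
Integrate backward from $T$. Using Minkowski's inequality in the form $\|\int_t^T|f|\,d\tau\|_{L^2_t}\le\int_0^T\tau^{1/2}|f|\,d\tau$, we get
$$
\sup|\tilde Y|+\|\tilde Y\|_{L^2_t}\lesssim(1+T)^{1/2}|Y(T)|+\mu\sup|\tilde z|,\qquad\sup|\tilde z-z(T)|\lesssim\mu\|\tilde Y\|_{L^2_t}. \tag{21}
$$

For small $\mu$, (21) gives $|\xi(t)|\lesssim(1+T)^{1/2}|\xi(T)|$ for every ray. This bounds $D\Phi_{T,t}$, and the same argument applies with $T$ replaced by any earlier time. A $2\times2$ matrix of determinant one has the same norm as its inverse, so (i) follows.

Under the hypotheses of (ii), $|Y(T)|\lesssim\mu(1+T)^{-1/2}$ and $|z(T)|=|n|^{-1}+O(\mu)$. Both left sides in (21) are then $O(\mu)$. Consequently
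$$
|\xi(t)|=e^{-I(t)}(1+O(\mu)),\qquad\|y\|_{L^2_t}\lesssim\mu,\qquad I(0)=\frac1{|n|}\int_0^T\partial_2j\,dt+O(\mu).
$$
This proves (ii) for small $\mu$. ∎

### 6.2 Adding one plane wave

Fix $\eta=1/20$.

**Proposition 9.** *There are $c_0,C_0>0$ and $\ell>1$, depending only on $n$ and $N$, such that for every $\Gamma\ge1$ there are $C_\Gamma$ and $\lambda_\Gamma$ with the following property.*

*Let $\bar U$ be a global smooth solution whose datum has frequencies of length at most $K$, where $K\ge1$. Assume*
$$
\|\bar U(0)\|_N\le1,\qquad\mathcal A(\bar U)\le\Gamma,\qquad\mathcal B(\bar U)\le\mu_\Gamma .
$$
*Let $0<\delta\le1$, and let $k$ satisfy $\lambda=|k|\ge\max(\lambda_\Gamma,K^\ell)$ and $w_k\ge\lambda^{-\eta}$. Then there is a global smooth solution $U$ whose datum has frequencies of length at most $\lambda^2$, with*
$$
\begin{aligned}
\|U(0)\|_N^2&\le\|\bar U(0)\|_N^2+C_\Gamma\delta^2+\lambda^{-1/2},\\
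\mathcal A(U)&\le\mathcal A(\bar U)+C_0\delta w_k+\lambda^{-1/2},\\
\mathcal B(U)^2&\le\mathcal B(\bar U)^2+C_0\delta^2+\lambda^{-1/2},\\
\mathcal I(U)&\ge\mathcal I(\bar U)+c_0\delta w_k-\lambda^{-1/2}.
\end{aligned}
$$

*Proof.* We add a wave packet that becomes a plane wave at a time $T$ by which $\bar U$ has decayed.

The parameters are chosen in this order. First $m$ is large, depending on $N$. Then $\kappa\in(0,\eta)$ is small, depending on $m$ and $N$. We set $T=\lambda^\kappa$ and $\ell=4s/\kappa$, so that $K\le T^{1/(4s)}$. Finally $\lambda_\Gamma$ is large. Implicit constants may depend on $\Gamma$, but not on $\bar U$, $K$, $k$ or $\delta$. Note that
$$
\theta_k\le\lambda^{\eta-s}\le\lambda^{-1}. \tag{22}
$$

**Step 1: the background.** For every $l$ we have $\|\bar U(0)\|_l\le K^l$. For $l\ge4$, Lemma 5 gives $\|\bar U(t)\|_l\lesssim K^l$ and $\|\bar U(t)\|_4\lesssim K^l(1+t)^{-(l-4)/(2s)}$. Taking $l$ large, depending on $\kappa$, we get
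$$
\|\bar U(t)\|_4\lesssim\lambda^{-N-2}t^{-2}\qquad(t\ge T). \tag{23}
$$
Choose a trajectory $\bar X$ of $\bar u$ that attains $\mathcal I(\bar U)$ up to an error $\lambda^{-1}$, and put $x_*=\bar X(T)$.

**Step 2: the packet and the datum.** Construct $W$ as in Section 5.1 with the constant function $\chi=\delta\operatorname{sgn}(k_1k_2)$. By (22), Lemma 8(ii) applies to all rays in that construction. So $Q\le1$, and $|\xi(0)|$ is bounded above and below.

We claim that $H\lesssim T^C$, with $C$ depending only on $m$ and $N$.

- By Step 1 and equation (1), each space-time derivative of $\bar U$ is bounded by a power of $T$.
- By Lemma 8(i), $D\bar\Phi_{t,t'}$, $|\xi|$ and $|\xi|^{-1}$ are $O(T^{1/2})$.
- Each higher derivative of the flow solves the linearized flow equation with a source made of lower derivatives. By variation of constants and induction, it is bounded by a power of $T$. The same then holds for the derivatives of $\xi$.
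- The equations (15) are integrated along this flow. Their integrating factors are bounded because $Q\le1$. So each derivative of $p_l$ and $q_l$ is bounded by a power of $T$.

This proves the claim. We choose $\kappa$ so small that each of the finitely many powers of $T$ used below is at most $\lambda^\eta$. Since $N\ge3$, (16) and (17) give
$$
\|u_W\|_\gamma+\|b_W\|_{\gamma+1}\lesssim\lambda^{\gamma-N+\eta}\quad(0\le\gamma\le m),\qquad\|\rho\|_{L^1_tL^2}+\|\rho\|_{L^2_tL^2}\lesssim\lambda^{-N-2+\eta}. \tag{24}
$$
Because $W$ is linear in $\chi$, (18) and (19) with $\chi=1$ give $\|W(0)\|_N\lesssim\delta$.

Let $\Pi$ be the projection onto frequencies of length at most $\lambda^2$. Let $U$ be the solution with datum $\bar U(0)+\Pi W(0)$. We have
$$
|\langle\bar U(0),\Pi W(0)\rangle_N|\le\|\bar U(0)\|_{N+1}\|W(0)\|_{N-1}\lesssim\lambda^{-1+2\eta}.
$$
This proves the first of the four inequalities. Also $\|U(0)\|_m\lesssim\lambda^m$ and $\|(1-\Pi)W(0)\|_0\lesssim\lambda^{-m}$.

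**Step 3: the plane wave.** For $t\ge T$, let $Z$ be the plane wave (20) with amplitude $\chi$, evaluated at $(t-T,\,x-x_*)$. Set $Z=0$ for $t<T$. The explicit formulas, with $a/(\lambda^2-\nu)=\nu/a$ and $T\le\theta_k^{-2}$, give
$$
\mathcal A(Z)\le C_0\delta w_k,\qquad\mathcal B(Z)^2\le C_0\delta^2, \tag{25}
$$
where $C_0$ does not depend on $\Gamma$. For $t\ge T$ they also give
$$
\partial_2j_Z=\frac{\delta w_k}{|n|}\,\frac{|k_2|}\lambda\,\nu e^{-\nu(t-T)}\cos k\cdot(x-x_*). \tag{26}
$$

Define $\tilde U=\bar U+W$ on $[0,T)$ and $\tilde U=Z$ on $[T,\infty)$. By (24) and (25), $\int_0^\infty g(\tilde U)\,dt\lesssim1$.

We estimate the jump of $\tilde U$ at $T$. By (18), the velocities of $W(T)$ and $Z(T)$ agree. By (22) and (23), $q_0(T)=i\chi\bar B(T)\cdot k/\lambda$ is $O(\lambda^{-1})$, so $\|b_W(T)\|_0\lesssim\lambda^{-N-2+\eta}$. By (22), $\|b_Z(T)\|_0\lesssim\lambda^{-N-2}$. Together with (23), this shows that the jump is $O(\lambda^{-N-2+\eta})$ in $L^2$.

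**Step 4: the error.** Put $V=(v,h)=U-\tilde U$ and $\Gamma_1=\Gamma+C_0\sup w_k+C_0+4$. Let $[0,T_*)$ be the maximal interval on which $U$ is smooth and $\int_0^tg(U)\,d\tau<\Gamma_1$. Until we have shown that $T_*=\infty$, all norms in time are restricted to this interval.

Apply Lemma 5(ii) before and after $T$. Apply Lemma 5(i) to $U$, $\bar U$ and $Z$, and use (24) for $W$. This gives
$$
\sup_t\|V\|_0+\Big(\int D_0(V)\,dt\Big)^{1/2}\lesssim\lambda^{-N-2+\eta},\qquad\sup_t\|V\|_m+\Big(\int D_m(V)\,dt\Big)^{1/2}\lesssim\lambda^m .
$$
If $m\ge3(N+2)/\eta$, interpolation yields
$$
\sup_t\|V\|_\gamma+\Big(\int D_\gamma(V)\,dt\Big)^{1/2}\lesssim\lambda^{\gamma-N-2+2\eta}\qquad(0\le\gamma\le3). \tag{27}
$$
Let $T_1=\lambda^{2s+2\eta}$. Apply Lemma 5(iii) to $U$ and to $Z$. If $m$ is large,
$$
\|V(t)\|_4\lesssim\lambda^mt^{-\frac{m-4}{2s}}\le t^{\frac m{2s+2\eta}-\frac{m-4}{2s}}\le t^{-2}\qquad(t\ge T_1). \tag{28}
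$$

We have $\|\nabla V\|_A\lesssim\|V\|_{2+\eta}$ and $\|\Theta\omega_V\|_A+\|\nabla j_V\|_A\lesssim D_{2+\eta}(V)^{1/2}$. Use (27) and Cauchy–Schwarz for $t\le T_1$, and (28) for $t\ge T_1$. Then
$$
\mathcal A(V)+\mathcal B(V)\lesssim T_1^{1/2}\lambda^{-N+3\eta}+T_1^{-1}\lesssim\lambda^{-1+4\eta}.
$$
By (24), the same bound holds for $\mathbf 1_{[0,T)}W$. Therefore
$$
U=\mathbf 1_{[0,T)}\bar U+Z+\mathcal R,\qquad\mathcal A(\mathcal R)+\mathcal B(\mathcal R)\lesssim\lambda^{-1+4\eta}. \tag{29}
$$
The first two terms have disjoint supports in time. So (25) and (29) give the stated bounds on $\mathcal A(U)$ and $\mathcal B(U)$ when $\lambda_\Gamma$ is large. These bounds imply $\int_0^{T_*}g(U)\,dt\le\Gamma_1-1$. Hence $T_*=\infty$.

**Step 5: the lower bound for $\mathcal I(U)$.** Let $X$ be the trajectory of $u$ with $X(T)=x_*$.

For $t\le T$,
$$
\frac d{dt}\bar\Phi_{T,t}(X(t))=D\bar\Phi_{T,t}(X(t))\,(u-\bar u)(t,X(t)).
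$$
By Lemma 8(i), (24) and (27), it follows that
$$
|X-\bar X|\lesssim T^2\sup_{[0,T]}\|u-\bar u\|_{L^\infty}\lesssim T^2\lambda^{-2+2\eta}\qquad\text{on }[0,T].
$$
Since $\nabla^2\bar j$ is bounded by a power of $T$, this and (23) give
$$
\int_0^T\partial_2\bar j(t,X(t))\,dt\ge\mathcal I(\bar U)-O(\lambda^{-1}). \tag{30}
$$

For $t\ge T$, the velocity of $Z$ is orthogonal to $k$. Hence
$$
|k\cdot\dot X|=|k\cdot v(t,X)|\le\lambda\big(\theta_k\|v\|_A+\|\Theta v\|_A\big).
$$
Use (27) with $\gamma=1+\eta$, together with (22) and (28). For all $t\ge T$,
$$
|k\cdot(X(t)-x_*)|\lesssim\lambda\big(\theta_kT_1+T_1^{1/2}\big)\lambda^{-N-1+3\eta}+\lambda T_1^{-1}\lesssim\lambda^{-1+6\eta}.
$$
So the cosine in (26) is at least $\frac12$ along $X$. Also $|k_2|\ge\lambda/2$. Thus
$$
\int_T^\infty\partial_2j_Z(t,X(t))\,dt\ge\frac{\delta w_k}{4|n|}.
$$
With (29) and (30), this proves the last inequality, with $c_0=1/(4|n|)$. ∎

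### 6.3 End of the proof of Theorem 1(b)

Fix $\varepsilon\in(0,1)$ and $L\ge1$. Put $\Gamma=C_0L+1$ and $\varepsilon_1=\min(\varepsilon,\mu_\Gamma)$.

Take the sequence of Lemma 4 with $d=2\ell$. Delete enough initial terms that $|k^{(1)}|\ge\lambda_\Gamma$ and $\sum_i|k^{(i)}|^{-1/2}\le\varepsilon_1^2/2$. For an integer $J$ set
$$
\Omega_J=\sum_{i\le J}w_{k^{(i)}}^2,\qquad\delta_i=\frac{L\,w_{k^{(i)}}}{\Omega_J}\quad(1\le i\le J).
$$
Then
$$
\sum_{i\le J}\delta_iw_{k^{(i)}}=L,\qquad\sum_{i\le J}\delta_i^2=\frac{L^2}{\Omega_J}.
$$
Since $\Omega_J\to\infty$, we can fix $J$ so that every $\delta_i\le1$ and $(C_0+C_\Gamma)L^2/\Omega_J\le\varepsilon_1^2/2$.

Start from the zero solution and apply Proposition 9 successively with $(k^{(i)},\delta_i)$, for $i=1,\dots,J$. The choices above keep its hypotheses valid at every step. We obtain a global smooth solution with
$$
\|U(0)\|_N\le\varepsilon,\qquad\mathcal A(U)\le\Gamma,\qquad\mathcal B(U)\le\mu_\Gamma,\qquad\mathcal I(U)\ge c_0L-1 .
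$$
Choose a trajectory $X$ and a time $T$ with $\int_0^T\partial_2j(t,X(t))\,dt\ge c_0L-2$. By Lemma 8(ii), the ray over $X$ with $\xi(T)=(0,1)$ has gain
$$
\mathcal G\ge s\Big(\frac{c_0L-2}{|n|}-1\Big)-1 .
$$
Since $L$ is arbitrary, (★) holds. This completes the proof of Theorem 1. ∎
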